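# CUSPIDAL MULTIPLICITIES OF A SIMPLE GROUP: APPLICATIONS OF STABLE CONJUGACY IN DEPTH ZERO

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an absolutely quasi-simple group over a number field. We prove that the multiplicities in the cuspidal spectrum of $G$ are unbounded whenever $G$ is not a quotient of a classical group. This covers all forms and all isogeny classes of the exceptional groups, as well as the spin and half-spin groups. We also prove that a split group with multiplicity one is $PGL_n$, $SO_{2n+1}$ or $Sp_{2n}$, or belongs to the family $SL_{2m}/\mu_m$ with $m$ odd, which we leave undecided.

**Résumé.** Les multiplicités cuspidales d'un groupe absolument quasi-simple sur un corps de nombres ne sont pas bornées dès que ce groupe n'est pas quotient d'un groupe classique. Les seuls groupes déployés qui puissent vérifier la multiplicité un sont $PGL_n$, $SO_{2n+1}$, $Sp_{2n}$ et les $SL_{2m}/\mu_m$ avec $m$ impair.

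## Introduction

Let $F$ be a number field with adèle ring $\mathbb A$, and let $G$ be an absolutely quasi-simple group over $F$. For an irreducible unitary representation $\pi$ of $G(\mathbb A)$, write $m(\pi)$ for its multiplicity in the space of cusp forms.

Lemaire and Waldspurger [LW] proved that an endoscopic datum of $G$ is determined by its localizations. One can ask the same of the objects that endoscopy is meant to classify: is an irreducible space of cusp forms determined by its local components? This is the multiplicity one problem. The answer is yes for $PGL_n$ [Sh] and $SL_2$ [Ra], and no for $SL_n$ with $n\ge3$ [Bl]. For split $G_2$, Gan, Gurevich and Jiang found that the multiplicities are not even bounded [GGJ], [Ga]. Their forms are non-tempered theta lifts. We know of no earlier result of this kind for $E_6$, $E_7$, $E_8$, or for spin groups of arbitrary rank.

Call $G$ *non-classical* in each of the following cases:

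- $G$ has type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$;
- $G$ is a trialitarian form of type $D_4$;
- over $\overline F$, $G$ is $Spin_n$ with $n\ge7$, or a half-spin group of rank at least $6$.

The other groups are the central quotients of the special linear, unitary, orthogonal and symplectic groups of simple algebras. Our first result is:

**Theorem 1.** *If $G$ is non-classical, the multiplicities $m(\pi)$ are unbounded. They remain unbounded when $\pi$ is required to be Steinberg at one place and supercuspidal at another.*

The conjectural explanation goes back to Labesse and Langlands [LL]. A member of a local packet should correspond to a representation $\rho_v$ of a component group. When endoscopy does not contribute, $m(\pi)$ should be proportional to $\prod_v\dim\rho_v$. Our proof uses neither packets nor parameters. At infinitely many places we construct a test function $g$ that detects a single square-integrable representation and has the same stable orbital integrals as twice an irreducible character of a hyperspecial subgroup. The elliptic part of the stable trace formula and a limit multiplicity argument then give one factor $2$ for each such place. There are two constructions of $g$.

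- **Case 1**: for spin and half-spin groups, we use a Deligne–Lusztig character that is irreducible at one vertex of the building and has a stable conjugate that splits at another.
- **Case 2**: for exceptional groups, we induce from a twisted Levi subgroup of type $B_2$, $G_2$ or ${}^3D_4$.

In Case 2, $g$ is modelled on the pseudo-coefficients of Schneider and Stuhler [SS], in the cuspidal form used by Mœglin and Waldspurger [MW]. For $G_2$ itself, the local endoscopic identities are studied in full in [Ta].

Theorem 1 leaves the quotients of classical groups. When they are split, we treat them with Blasius's idea of using homomorphisms to $\hat G$ that are conjugate element by element but not globally (see also [Lr], [Lp], [Wg], [CG]). Our second result is:

**Theorem 2.** *Suppose that $G$ is split and that $m(\pi)\le1$ for all $\pi$. Then $G$ is $PGL_n$, $SO_{2n+1}$, $Sp_{2n}$, or $SL_{2m}/\mu_m$ with $m\ge3$ odd.*

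In the converse direction, Arthur's formula [A3] gives multiplicity one for $SO_{2n+1}$ and $Sp_{2n}$ wherever the local packets are multiplicity free, in particular for all generic parameters. We do not decide the last family. It contains no simply connected group and no adjoint group.

Section 1 proves Theorem 1 and Section 2 proves Theorem 2. Only 2.2 and 2.3 use Arthur's classification, whose last ingredients are supplied by [AGIKMS] and [HD]. From 1.3 to 1.9 the base field is local.

## 1. Unbounded multiplicities

### 1.1. The result

Assume that $G$ is non-classical. Call a finite place $v$ *good* if two conditions hold:

- its residual characteristic exceeds a bound depending only on the root datum of $G$;
- $G_v$ is split or, when $G$ is trialitarian, unramified of type ${}^3D_4$.

By Chebotarev's theorem there are infinitely many good places. Fix three of them, $v_1,v_2,v_3$, and an irreducible supercuspidal representation $\tau$ of $G(F_{v_1})$. The following statement contains Theorem 1.

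**Theorem.** *Let $V$ be a set of $n\ge1$ good places other than $v_1,v_2,v_3$. There is a representation $\pi$ with $m(\pi)\ge2^n$ such that $\pi_{v_1}=\tau$, $\pi_{v_2}$ is the Steinberg representation, and $\pi_v$ is square-integrable for all $v\in V$.*

### 1.2. Reduction to a local statement

Fix Haar measures, and let $\mathrm{ch}:G\to G/\!/G$ be the quotient by conjugation. For $f,f'\in C_c^\infty(G(F_v))$, write $f\sim f'$ if the measures $f\,dx$ and $f'dx$ have the same image under $\mathrm{ch}$. By Weyl's integration formula, this means that $f$ and $f'$ have the same strongly regular stable orbital integrals.

**Proposition.** *At a good place $v$ there are $g,h\in C_c^\infty(G(F_v))$ such that:*

(i) *$g\sim2h$;*

(ii) *$h(1)>0$, and $\operatorname{tr}\pi(h)$ is a non-negative integer for every irreducible $\pi$;*

(iii) *$\operatorname{tr}\pi(g)=0$ for all but finitely many irreducible $\pi$;*

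(iv) *at most one square-integrable $\delta$ has $\operatorname{tr}\delta(g)\ne0$, and this trace is then $\pm1$.*

The proof occupies 1.3–1.9. Here we deduce the theorem of 1.1.

Let $f_{v_1}$ be a matrix coefficient of $\tau^\vee$ with $\operatorname{tr}\tau(f_{v_1})=1$. Let $f_{v_2}$ be Kottwitz's Euler–Poincaré function, with the sign for which its trace in the Steinberg representation $\mathrm{St}$ is $1$. Both functions are positive at $1$.

By [K2, §2], the orbital integrals of $f_{v_2}$ vanish outside the elliptic semisimple set and are constant on strongly regular stable classes. The only other unitary representation in which $f_{v_2}$ has non-zero trace is the trivial one. By strong approximation, it cannot occur in a cuspidal representation with component $\tau$ at $v_1$.

Let $f=\bigotimes f_v$ have these two components and be $K$-finite at infinity. The simple trace formula [A1, §7] reads

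$$\sum_\pi m(\pi)\operatorname{tr}\pi(f)=\sum_\gamma a(\gamma)O_\gamma(f).\tag{1}$$

Here $\gamma$ runs over the elliptic semisimple classes of $G(F)$, and $a(1)>0$. We have

(2) if $f_v\sim0$ for some $v\in V$, both sides of (1) vanish.

This is Kottwitz's use of the Euler–Poincaré function. The right side of (1) is a linear combination, over the elliptic endoscopic data, of stable elliptic sums evaluated at the transfers of $f$. See [K1, Theorem 9.6], and [La1], [La2] for groups that are not simply connected. The transfer of $f_{v_2}$ to every proper datum can be taken to be $0$. So can the transfer of $f_v$ to the principal datum. This proves (2).

Let $\sigma$ run over the irreducible unitary representations of the adelic group outside $V\cup\{v_1,v_2\}$. Put $m(\pi_V,\sigma)=m(\pi_V\otimes\tau\otimes\mathrm{St}\otimes\sigma)$. Let $g_V$ and $h_V$ be the products over $V$ of the functions in the proposition.

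The difference $g_V-2^nh_V$ is a sum of $n$ pure tensors, each with a factor $\sim0$. By (2) and linear independence of characters [LL, Lemma 6.1], we have for every $\sigma$

$$\sum_{\pi_V}m(\pi_V,\sigma)\operatorname{tr}\pi_V(g_V)=2^nA(\sigma),\qquad A(\sigma):=\sum_{\pi_V}m(\pi_V,\sigma)\operatorname{tr}\pi_V(h_V).\tag{3}$$

By (ii), $A(\sigma)$ is a non-negative integer.

It remains to remove the $\pi_V$ that are not square-integrable. We use the argument of DeGeorge and Wallach [DW]. Outside $V\cup\{v_1,v_2\}$, take $f^{(j)}=f_\infty\otimes\mathbf 1_{K_j}$. Here $f_\infty$ has the form $\varphi^**\varphi$ with $f_\infty(1)=1$. The $K_j$ are decreasing compact open subgroups whose components at $v_3$ shrink to $\{1\}$. Put $w_j(\sigma)=\operatorname{tr}\sigma(f^{(j)})\ge0$.

For fixed $f_V$, only finitely many values of $\mathrm{ch}(\gamma)$ contribute to (1) as $j$ varies. For large $j$ only $\mathrm{ch}(1)$ remains, and then $\gamma=1$. So there is $C>0$, independent of $f_V$, such that

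$$\sum_{\pi_V,\sigma}m(\pi_V,\sigma)\operatorname{tr}\pi_V(f_V)\,w_j(\sigma)=Cf_V(1)\quad\text{for large }j.\tag{4}$$

Let us show that

(5) if $\pi_V$ is unitary and not square-integrable, then $\sum_\sigma m(\pi_V,\sigma)w_j(\sigma)\to0$.

Take the complex conjugate of the diagonal coefficient of a smooth unit vector of $\pi_V$. Let $\varphi$ be its restriction to a large compact open set, and put $f_V=\varphi^**\varphi$. All terms in (4) are then non-negative. Moreover $\operatorname{tr}\pi_V(f_V)\ge\|\varphi\|_2^4$ and $f_V(1)=\|\varphi\|_2^2$. The upper limit in (5) is therefore at most $C\|\varphi\|_2^{-2}$, which is arbitrarily small. This proves (5).

Let $E(\sigma)$ be the contribution to the left side of (3) of the $\pi_V$ that are not square-integrable. By (iii) and (5), $\sum_\sigma|E(\sigma)|w_j(\sigma)\to0$. By (4), $\sum_\sigma A(\sigma)w_j(\sigma)=Ch_V(1)>0$ for large $j$. Hence some $\sigma$ satisfies $|E(\sigma)|<A(\sigma)$.

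For this $\sigma$, the square-integrable contribution to (3) exceeds $(2^n-1)A(\sigma)\ge2^n-1$. By (iv), it equals $\pm m(\bigotimes_{v\in V}\delta_v,\sigma)$. This proves the theorem of 1.1.

### 1.3. Hypotheses and definitions

Until the end of this section, $F$ is the completion at a good place. Its residue field $k$ has $q$ elements, $\varpi$ is a uniformizer, and $F^{nr}$ is its maximal unramified extension.

For a point $y$ of the building $\mathcal B(G)$, let $G_y$ be the parahoric subgroup and $G_y^+$ its pro-unipotent radical. Write $G_y/G_y^+=\mathsf G_y(k)$. Fix a hyperspecial vertex $x_0$, with reductive model $\mathcal G$ over the ring of integers $\mathcal O$, and put $\mathsf G=\mathsf G_{x_0}$.

If $\phi$ is a class function on $\mathsf G_y(k)$, let $[\phi]$ be its inflation to $G_y$, divided by $\operatorname{vol}(G_y)$ and extended by zero. Call a test function *integral* if its traces in all irreducible representations are integers. If $\phi$ is a virtual character, $[\phi]$ is integral. If $\phi$ is an irreducible character, $[\phi]$ satisfies condition (ii) of 1.2.

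Let $S$ be an unramified maximal torus of $G$, with reduction $\mathsf S$, and let $\theta$ be a character of $\mathsf S(k)$. For $y\in\mathcal B(S)$, put
$$r_y(S,\theta)=[R_{\mathsf S}^{\mathsf G_y}\theta],$$
where $R$ is Deligne–Lusztig induction. We use two facts:

(1) the traces of $r_y(S,\theta)$ do not depend on $y\in\mathcal B(S)$;

(2) if $(S,\theta)$ and $(S',\theta')$ are stably conjugate, then $r_y(S,\theta)\sim r_{y'}(S',\theta')$.

For $y'$ near $y$, the group $\mathsf G_{y'}$ is the Levi quotient of a $k$-parabolic subgroup of $\mathsf G_y$. So (1) follows from transitivity of induction and Frobenius reciprocity. Assertion (2) is the main theorem of Kazhdan and Varshavsky [KV, §2.2], applied to the principal endoscopic datum.

Put $X=X^*(S)$ and let $W$ be the absolute Weyl group. The characters of $\mathsf S(k)$ correspond to the elements $\lambda\in X\otimes\mathbb Q/\mathbb Z$ fixed by Frobenius [DL, §5]. Frobenius acts as $qw$, with $w$ of finite order. Let $X'$ be a $w$-stable direct summand of $X$, and let $\lambda_0\in X\otimes\mathbb Q/\mathbb Z$. For large $q$ we have

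(3) there is a Frobenius-fixed $a\in X'\otimes\mathbb Q/\mathbb Z$ such that every element of $W$ fixing $\lambda_0+a$ fixes $X'$ pointwise.

Indeed, the Frobenius-fixed $a$ form the group of $k$-points of a torus of dimension $d=\operatorname{rk}X'$, so there are at least $(q-1)^d$ of them. Suppose that $u\in W$ does not fix $X'$ pointwise. The $a$ for which $u$ fixes $\lambda_0+a$ lie in one coset of the subgroup killed by all the $(u-1)w^i$. That subgroup consists of the $k$-points of a group of dimension less than $d$ with boundedly many components. It has $O(q^{d-1})$ elements, and (3) follows.

### 1.4. Negligible functions

Let $\mathsf L$ be a connected reductive $k$-group. For semisimple $s\in\mathsf L(k)$, write $\mathsf L^s$ for its connected centralizer. Call a class function $\phi$ on $\mathsf L(k)$ *negligible* if
$$\sum_{t\in(\mathsf L^s)_{ad}(k)}\phi(s\cdot tut^{-1})=0$$
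for every such $s$ and every unipotent $u\in\mathsf L^s(k)$. As usual, a function is *uniform* if it is a linear combination of Deligne–Lusztig characters.

**Lemma.** (i) *If $\phi$ is negligible on $\mathsf G(k)$, then $[\phi]\sim0$.*

(ii) *Lusztig induction preserves negligible functions.*

(iii) *Let $\phi$ be orthogonal to the uniform functions on $\mathsf L(k)$. If $\mathsf L_{ad}$ has type $B_2$ or ${}^3D_4$, then $\phi$ is negligible. The same holds for $\mathsf L=G_2$ if $\phi$ vanishes on the unipotent elements.*

*Proof.* (i) Lift $s$ to an element $\dot s\in\mathcal G(\mathcal O)$ of the same order. Its connected centralizer $\mathcal G^s$ is a reductive $\mathcal O$-group with special fibre $\mathsf G^s$. The morphism
$$\mathcal G\times\mathcal G^s\to\mathcal G,\qquad(a,b)\mapsto a\dot sba^{-1},$$
is smooth at $(1,u)$, because $\mathrm{Ad}(su)-1$ is invertible on $\mathrm{Lie}\,\mathsf G/\mathrm{Lie}\,\mathsf G^s$. By Hensel's lemma, it sends the uniform probability measure above $(1,u)$ to the one above $su$.

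The image of the latter under $\mathrm{ch}$ is therefore the image, under $b\mapsto\mathrm{ch}(\dot sb)$, of the uniform measure above $u$ in $\mathcal G^s(\mathcal O)$. Each $t$ lifts to $(\mathcal G^s)_{ad}(\mathcal O)$, which preserves this map. So the image is the same for $su$ and for $s\cdot tut^{-1}$, and (i) follows.

(ii) Let $\phi$ be negligible on a twisted Levi subgroup of $\mathsf L$. By the character formula [DM, 12.2], the value at $su$ of the induced function is a linear combination of sums
$$\sum_{u'}Q_{\mathsf M}^{\mathsf L^s}(u,u'^{-1})\,\phi'(su').$$
Here $\phi'$ is a conjugate of $\phi$, $\mathsf M$ is the connected centralizer of $s$ in the corresponding Levi subgroup, and $u'$ runs over the unipotent elements of $\mathsf M(k)$.

The Green function $Q_{\mathsf M}^{\mathsf L^s}$ is invariant under simultaneous conjugation by the subgroup $(\mathsf M/Z(\mathsf L^s))(k)$ of $(\mathsf L^s)_{ad}(k)$. This subgroup maps onto $\mathsf M_{ad}(k)$, because $Z(\mathsf M)/Z(\mathsf L^s)$ is connected. Averaging over it kills the displayed sum.

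(iii) By the character formula, $u\mapsto\phi(su)$ is orthogonal to all Green functions of $\mathsf L^s$. So is its average under $(\mathsf L^s)_{ad}(k)$, which is a class function on the unipotent elements of that adjoint group.

Green functions are linearly independent. The average therefore vanishes whenever the adjoint group has as many rational unipotent classes as rational classes of maximal tori. This holds when all factors have type $A$, which covers every non-central $s$. For odd $q$ it also holds in type $B_2$, with five classes, and in type ${}^3D_4$, with seven [Sp]. The only remaining case is $s=1$ in $G_2$, which is covered by the hypothesis. ∎

### 1.5. Cuspidal functions and square-integrable representations

A class function is *cuspidal* if all its proper Harish-Chandra restrictions vanish. Consider a finite sum $g=\sum_i[\phi_i]$, where $\phi_i$ is cuspidal on $\mathsf G_{x_i}(k)$ and $x_i$ is a vertex. Put
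$$N(g)=\sum_{i,j}\ \sum_{\substack{a\in G_{x_i}\backslash G(F)\\ ax_j=x_i}}\langle\phi_i,{}^a\phi_j\rangle .$$

**Lemma.** *Only finitely many irreducible $\pi$ have $\operatorname{tr}\pi(g)\ne0$. Moreover $\sum_\delta|\operatorname{tr}\delta(g)|^2\le N(g)$, where $\delta$ runs over the square-integrable representations.*

*Proof.* Let $P=MU$ be a proper parabolic subgroup. Since $x_i$ is a vertex, $P(F)\cap G_{x_i}$ reduces to a proper parabolic subgroup, and $U(F)\cap G_{x_i}$ to its unipotent radical. Hence $\int_{U(F)}g(mu)\,du=0$ for all $m\in M(F)$. In other words, $g$ is strongly cuspidal.

In particular $g$ has trace zero in properly induced representations. In each Bernstein component, only finitely many irreducible characters lie outside the span of the properly induced ones [BDK, §3]. This gives the first assertion.

Put $K(a)=\int g(b)\overline{g(a^{-1}ba)}\,db$. For distinct vertices $x,y$, the group $G_x\cap G_y$ reduces to a proper parabolic subgroup of $\mathsf G_x(k)$, and $G_x\cap G_y^+$ to its unipotent radical. So the $(i,j)$ term of $K(a)$ vanishes unless $ax_j=x_i$. It follows that $\int K(a)\,da=N(g)$.

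The non-elliptic regular orbital integrals of $g$ vanish. The local trace formula for strongly cuspidal functions ([A2], [BP, §5.5]) therefore identifies $\int K$ with the squared $L^2$-norm of the normalized elliptic orbital integrals of $g$. The normalized characters of the $\delta$ are orthonormal in the same space. Their pairings with these orbital integrals are the traces $\operatorname{tr}\delta(g)$. Bessel's inequality concludes the proof. ∎

To prove the proposition of 1.2, it is now enough to find a function $g$ of the above form such that

(1) $g$ is integral, $N(g)=1$, and $g\sim\pm2[\chi]$ for an irreducible character $\chi$ of $\mathsf G(k)$.

One then takes $h=[\chi]$ and changes the sign of $g$ if necessary.

### 1.6. Spin and half-spin groups

Let $X$ and $Y$ be the character and cocharacter lattices, in the usual coordinates $e_1,\dots,e_n$. Choose orthogonal roots $\beta_1,\dots,\beta_l$ and an element $w\in W$ as follows.

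- For $Spin_{2n+1}$ with $n\ge3$, and for half-spin groups with $n\ge6$, take $e_1-e_2,\ e_3-e_4,\dots$, followed by $e_n$ if $n$ is odd. Take $w=-1$. Of the two isomorphic half-spin groups, use the one for which $\frac12\sum\beta_i\in X$.
- For $Spin_{2n}$ with $n\ge4$, take $e_1\pm e_2$. Let $w$ be $-1$ on $e_1,e_2,e_3$ and a negative cycle on the other coordinates.

Put $c=\prod_i s_{\beta_i}$, $\mu=e_1+e_3$ and $z=\mu/2$. Then $l\ge2$, $w$ has no non-zero fixed vector, $w\beta_i=-\beta_i$, and $\mu$ is a coroot with $w\mu=-\mu$. Inspection gives

(1) the only roots in the span of the $\beta_i$ are the $\pm\beta_i$, and $\frac12\sum_{i\in I}\beta_i\in X$ if and only if $I=\emptyset$ or $I=\{1,\dots,l\}$;

(2) $z-cz\notin Y$.

For (2), the vector $z-cz$ is not in $\mathbb Z^n$ for $Spin_{2n+1}$. For half-spin groups it has both zero and half-integral coordinates. For $Spin_{2n}$ it equals $e_1$.

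Let $S$ be an unramified torus of type $w$ with $\mathcal B(S)=\{x_0\}$. The element $\lambda_0=\frac14\sum\beta_i$ of $X\otimes\mathbb Q/\mathbb Z$ is fixed by Frobenius, since $q$ is odd. Apply 1.3(3) with $X'=X^c$. We obtain $\lambda=\lambda_0+a$, and hence a character $\theta$ of $\mathsf S(k)$.

By (1), the pointwise stabilizer of $X^c$ is generated by the $s_{\beta_i}$. The product $\prod_{i\in I}s_{\beta_i}$ moves $\lambda$ by $-\frac12\sum_{i\in I}\beta_i$. Thus

(3) the stabilizer of $\lambda$ in $W$ is $\{1,c\}$.

It follows that $R_{\mathsf S}^{\mathsf G}\theta$ has squared norm $2$. Take a regular embedding of $\mathsf G$ in a group with connected centre, and extend $\theta$. The stabilizer of the extension is generated by reflections [DL, 5.13]. It is trivial, because $c$ is not a reflection.

So $\pm R_{\mathsf S}^{\mathsf G}\theta$ is the restriction of an irreducible character. It is therefore a sum $\chi+\chi'$ of two irreducible characters conjugate under $\mathsf G_{ad}(k)$. Lifting the conjugating element to $\mathcal G_{ad}(\mathcal O)$ gives $[\chi]\sim[\chi']$. Hence
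$$r_{x_0}(S,\theta)\sim\pm2[\chi].\tag{4}$$

Identify the apartment of $S$ over $F^{nr}$ with $Y\otimes\mathbb R$, with origin $x_0$. The element $\mu(\varpi)$ defines an unramified cocycle in the preimage of $S$ in $G_{sc}$. This cocycle is trivial in $H^1(F,G_{sc})$. It therefore gives a stable conjugate $(S',\theta')={}^b(S,\theta)$ with $b\in G(F^{nr})$.

After transport by $b$, Frobenius acts on the apartment of $S'$ with linear part $w$ and translation $\pm\mu$. Its fixed point is $x=b(\pm z)$. Put
$$g=r_x(S',\theta').$$
Since $\mathsf S'$ is anisotropic, $x$ is a vertex and $R_{\mathsf S'}^{\mathsf G_x}\theta'$ is cuspidal. The function $g$ is integral, and $g\sim\pm2[\chi]$ by (4) and 1.3(2).

By the orthogonality formula for Deligne–Lusztig characters, $N(g)$ counts the elements of $N_{G(F)}(S')/S'(F)$ that fix $\theta'$. Such an element acts on the apartment as an element of $Y\rtimes W$ fixing $\pm z$. Its linear part is $1$ or $c$ by (3), and $c$ is excluded by (2). So $N(g)=1$, and 1.5(1) holds.

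### 1.7. Induction from a twisted Levi subgroup

Let $H$ be an $F$-subgroup of $G$ that becomes a Levi subgroup over $F^{nr}$. Assume that its centre is anisotropic. Assume also that $H_{der}$ is simply connected, or that $H=G$ has type ${}^3D_4$. We have $\mathcal B(H)\subset\mathcal B(G)$, and $\mathsf H_y$ is a twisted Levi subgroup of $\mathsf G_y$ for $y\in\mathcal B(H)$.

Let $\mathsf C$ be the reduction of the torus $H/H_{der}$. A character $\theta$ of $\mathsf C(k)$ pulls back to every $\mathsf H_y(k)$, and to $\mathsf S(k)$ for every unramified maximal torus $S\subset H$. By 1.3(3) we can choose $\theta$ so that

(1) the stabilizer in $W$ of the corresponding $\lambda$ is the Weyl group of $H$.

For a linear combination $\psi$ of unipotent characters of $\mathsf H_y(k)$, put
$$I_y(\psi)=R_{\mathsf H_y}^{\mathsf G_y}(\theta\psi).$$
By (1) and [DM, 13.25], $I_y$ is an isometry that sends irreducible characters to irreducible characters up to sign. Its image lies in the geometric Lusztig series of $\lambda$. By transitivity, $[I_y(R_{\mathsf S}^{\mathsf H_y}1)]=r_y(S,\theta)$. By the lemma of 1.4, $I_y$ preserves negligible functions.

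If $y$ is a vertex of $\mathcal B(H)$, the centre of $\mathsf H_y$ is anisotropic. Then $y$ is a vertex of $\mathcal B(G)$, and the Mackey formula [BM] shows that $I_y$ preserves cuspidal functions.

Let $x_i$ be vertices of $\mathcal B(H)$ such that the absolute root systems of the $\mathsf H_{x_i}$ are pairwise non-isomorphic. Let $\psi_i$ be cuspidal linear combinations of unipotent characters of these groups. Let us show that

(2) the function $g=\sum_i[I_{x_i}\psi_i]$ satisfies $N(g)=\sum_i\|\psi_i\|^2$.

If $H=G$ has type ${}^3D_4$, this is immediate, because the stabilizers of vertices are parahoric subgroups.

In the other cases, choose unramified maximal tori $S_i\subset H$ with $x_i\in\mathcal B(S_i)$. Suppose that $ax_j=x_i$ and $\langle I_{x_i}\psi_i,{}^aI_{x_j}\psi_j\rangle\ne0$. The two Lusztig series then coincide. So there is $b$ in the parahoric subgroup of $G(F^{nr})$ at $x_i$ such that $ba$ carries $(S_j,\lambda)$ to $(S_i,\lambda)$. By (1), $ba\in H(F^{nr})$.

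Since $ba$ sends $x_j$ to $x_i$, we get $i=j$. As $H_{der}$ is simply connected, the stabilizer of $x_i$ in $H(F^{nr})$ is a parahoric subgroup, and it lies in the parahoric subgroup of $G(F^{nr})$. Hence $a\in G_{x_i}$. This proves (2).

To construct $H$, choose a Levi subsystem $\Psi$ and an element $w\in W$ normalizing it. Take the subgroup generated by a maximal $\mathcal O$-torus of $\mathcal G$ of type $w$ and the root subgroups of $\Psi$. Then $x_0$ is a hyperspecial vertex of $\mathcal B(H)$. Put $\mathsf H=\mathsf H_{x_0}$.

Below, $H$ has type $B_2$, $G_2$ or ${}^3D_4$. In these types, an elliptic unramified maximal torus is determined up to stable conjugacy by the characteristic polynomial $P$ of Frobenius on the root lattice of $H$. Write $R_P$ for the corresponding unipotent Deligne–Lusztig character, at whichever vertex is under consideration. The cyclotomic polynomials are denoted $\Phi_d$.

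### 1.8. Type $F_4$

Take $\Psi$ of type $B_2$ and $w=-1$. The centre of $H$ is an anisotropic torus, so $H^1(F,H)\to H^1(F,H_{ad})=\mathbb Z/2$ is surjective. Also $H^1(F,G)=1$. Thus $H$ has a stable conjugate $H'\subset G$ whose adjoint group is not split. The groups $H$ and $H'$ have the same torus $\mathsf C$, and we use the same $\theta$ for both.

An alcove of $\mathcal B(H')$ is a segment. At its ends $x_1,x_2$, the reductive quotients have types $A_1(q^2)$ and $A_1(q)$. Their elliptic tori have polynomials $\Phi_4$ and $\Phi_2^2$. Put
$$g=\tfrac12[I_{x_1}R_{\Phi_4}]-\tfrac12[I_{x_2}R_{\Phi_2^2}].$$

At either end, the elliptic Deligne–Lusztig character is $1-\mathrm{St}$, and that of the maximally split torus is $1+\mathrm{St}$. By 1.3(1), $g$ has the same traces as $[I_{x_1}1]-[I_{x_2}1]$. So $g$ is integral. By 1.7(2), $N(g)=\frac12+\frac12=1$.

Let $\xi$ be the cuspidal unipotent character of $\mathsf H(k)$, of degree $\frac12q(q-1)^2$. Its uniform projection is $\frac14(R_{\Phi_4}-R_{\Phi_2^2})$, by [Lu, 4.23]. Using 1.3(2) and then the lemma of 1.4, we obtain
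$$g\sim\tfrac12\big[I_{x_0}(R_{\Phi_4}-R_{\Phi_2^2})\big]\sim2[I_{x_0}\xi].$$
This proves 1.5(1).

### 1.9. The other exceptional types

In types $G_2$ and ${}^3D_4$, take $H=G$.

In type $E_6$, let $\Psi$ be the subsystem $D_4$ spanned by the central node and its neighbours. Let $w_0\in W$ be a rotation of order $3$ of the completed Dynkin diagram. It acts on $\Psi$ by triality, and its fixed plane lies in the span of $\Psi$. Take $w=w_0$. In types $E_7$ and $E_8$, take the same $\Psi\subset E_6$ and $w=-w_0$.

In these three cases $H$ has type ${}^3D_4$ and anisotropic centre. The group $\pi_1(H_{der})$ is a $2$-group that embeds in the fundamental group of a semisimple group of type $E_6$. It is therefore trivial, and 1.7 applies.

In all cases the relative affine Weyl group of $H$ has type $\tilde G_2$. Let $x_0,x_1,x_2$ be the vertices of an alcove, and let $s_i$ be the reflection in the side opposite $x_i$. Number the vertices so that their stabilizers $W_0,W_1,W_2$ have orders $12,4,6$. The group $\mathsf H_{x_2}$ has type $A_2(q)$. The group $\mathsf H_{x_1}$ has type $A_1(q)\times A_1(q)$ or $A_1(q)\times A_1(q^3)$.

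Define a character $\varepsilon$ of the affine Weyl group by $\varepsilon(s_0)=\varepsilon(s_1)=1$ and $\varepsilon(s_2)=-1$. Let $\chi_i$ be the unipotent principal series character of $\mathsf H_{x_i}(k)$ attached to $\varepsilon|_{W_i}$. Thus $\chi_2=1$ and $\chi_1=1\otimes\mathrm{St}$. The degree of $\chi_0$ is $\frac13q\Phi_3\Phi_6$ in type $G_2$ and $q^7\Phi_{12}$ in type ${}^3D_4$.

Let $\psi_i$ be the orthogonal projection of $\chi_i$ on the cuspidal functions, and put
$$g=\sum_{i=0}^2[I_{x_i}\psi_i].$$

Let $R$ be the unipotent Deligne–Lusztig character of the maximally split torus. Let $R^{(j)}$ be that of a torus which is elliptic in the reductive quotient along the side fixed by $s_j$. At $x_i$, the characters $R$ and $R^{(j)}$ with $j\ne i$ span the unipotent functions obtained by proper Harish-Chandra induction. Their scalar products with $\chi_i$ are $1$ and $\varepsilon(s_j)$. Therefore
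$$\chi_i=\psi_i+\frac1{|W_i|}R+\frac14\sum_{j\ne i}\varepsilon(s_j)R^{(j)},\qquad\|\psi_i\|^2=\frac12-\frac1{|W_i|}.\tag{1}$$
Since $\sum_i|W_i|^{-1}=\frac12$, assertion 1.7(2) gives $N(g)=1$.

Let $r$ and $r^{(j)}$ be the test functions obtained from $R$ and $R^{(j)}$. By 1.3(1), their traces do not depend on the point used. Summing (1) over $i$ shows that $g$ has the same traces as
$$\sum_i[I_{x_i}\chi_i]-\sum_j\tfrac12\big(r+\varepsilon(s_j)r^{(j)}\big)+r.$$
Along the $j$-th side, $\frac12(R+\varepsilon(s_j)R^{(j)})$ is the trivial character or the Steinberg character. Hence $g$ is integral.

Let $A$ and $B$ be the polynomials of the elliptic tori at $x_2$ and $x_1$. Then $\psi_2=\frac13R_A$ and $\psi_1=-\frac14R_B$. By 1.3(2),
$$g\sim\big[I_{x_0}\big(\psi_0+\tfrac13R_A-\tfrac14R_B\big)\big].\tag{2}$$

Let $\xi$ be the cuspidal unipotent character $G_2[1]$ or ${}^3D_4[1]$ of $\mathsf H(k)$. The known decompositions of Deligne–Lusztig characters ([Lu, 4.23], [Ca, Chapter 13], [Sp]) give the following table.

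| | $G_2$ | ${}^3D_4$ |
|---|---|---|
| $A,\ B$ | $\Phi_3,\ \Phi_2^2$ | $\Phi_3^2,\ \Phi_2^2\Phi_6$ |
| degree of $\xi$ | $\frac16q\Phi_1^2\Phi_6$ | $\frac12q^3\Phi_1^2\Phi_{12}$ |
| uniform projection of $\psi_0$ | $-\frac1{12}R_B$ | $-\frac1{12}R_A-\frac1{12}R_B+\frac1{12}R_{\Phi_6^2}$ |
| uniform projection of $\xi$ | $\frac16R_A-\frac16R_B$ | $\frac18R_A-\frac16R_B+\frac1{24}R_{\Phi_6^2}$ |

In both columns, the function
$$\nu=\psi_0+\tfrac13R_A-\tfrac14R_B-2\xi$$
is orthogonal to the uniform functions. Let us show that

(3) $\nu$ is negligible.

In type ${}^3D_4$ this follows from the lemma of 1.4. In type $G_2$ we must also check that $\nu$ vanishes on the unipotent elements.

The function $\nu$ is the non-uniform part of $\chi_0-2\xi$. It is a combination of the four non-uniform almost characters of the family attached to $\mathfrak S_3$. In good characteristic, only the one indexed by $(1,\mathrm{sgn})$ is non-zero on the unipotent elements, as the character table [CR] shows. By the Fourier matrix of $\mathfrak S_3$, its coefficient is $\frac13$ in $\chi_0$ and $\frac16$ in $\xi$. So it does not occur in $\nu$. This proves (3).

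By (2), (3) and the lemma of 1.4, $g\sim2[I_{x_0}\xi]$. Thus 1.5(1) holds in every case. The proposition of 1.2 and Theorem 1 are proved.

## 2. Split groups with multiplicity one

### 2.1. Parameters with finite image

From now on $F$ is again a number field, and $G$ is split. Let $\Gamma$ be a finite nilpotent group. Then

(1) $\Gamma$ is the Galois group of an extension of $F$ all of whose decomposition groups are cyclic.

Over $\mathbb Q$, Shafarevich's construction gives such an extension for every solvable group, as Sonn observed [So]. Apply this to a large power of $\Gamma$. One of the resulting linearly disjoint $\Gamma$-extensions meets $F$ in $\mathbb Q$, which gives (1).

Fix such an extension. Every irreducible representation of $\Gamma$ then corresponds to a cuspidal representation of a general linear group, compatibly with the local correspondences [AC, Chapter 3, §7]. The local parameters are sums of characters of finite order. The representations constructed below are therefore tempered everywhere, so their discrete and cuspidal multiplicities agree [Wa].

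Let $D\subset O_2(\mathbb R)$ be the dihedral group of order $8$. Fix a character $\nu:D\to\{\pm1\}$ that is non-trivial on the rotations of order $4$.

### 2.2. Even special orthogonal groups

The mechanism in this case is well known (see [Wg]). We need an example in every rank. For $n\ge3$, put
$$\Gamma_n=\Big\{(g_1,\dots,g_n)\in D^n:\ \det g_2=\nu(g_1),\ \prod_i\det g_i=1\Big\}\subset SO_{2n}(\mathbb C).$$
Its standard representation $\phi=\rho_1\oplus\dots\oplus\rho_n$ is a sum of distinct irreducible orthogonal representations of dimension $2$. Moreover

(1) every element of $\Gamma_n$ has an eigenvalue $\pm1$.

Indeed, this holds for $g_1$ unless $g_1$ is a rotation of order $4$, and in that case $g_2$ is a reflection.

By 2.1, $\phi$ defines a generic discrete parameter of $SO_{2n}$. All its constituents have even dimension, so Arthur's integer $m_\phi$ equals $2$. Let $\pi$ be the member of the packet whose local characters are trivial. By [A3, Theorem 1.5.2], it occurs twice when representations are counted up to conjugation by the groups $O_{2n}(F_v)$.

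By (1), each $\phi_v$ has a one-dimensional orthogonal constituent. So $\pi_v$ is invariant under $O_{2n}(F_v)$, by [A3, Theorem 2.2.4]. Hence $m(\pi)\ge2$.

### 2.3. Adjoint groups of types $C$ and $D$

Let $G=PGSp_{2n}$ with $n\ge3$, or $G=PGSO_{2n}$ with $n\ge4$. Let $G^1$ be $Sp_{2n}$ or $SO_{2n}$ accordingly. Then $\hat G=Spin_N(\mathbb C)$ with $N\ge7$. For $N=7$, examples of the following kind are studied in [CG].

Let $r\ge3$ be the largest odd integer at most $N-4$, and consider the group $D\times\{\pm1\}\times\{\pm1\}^{r-2}$. Let $\rho$ be the standard representation of $D$, and let $\eta$ be the character given by the second factor. Put $\chi_1=\nu$, let $\chi_2,\dots,\chi_{r-1}$ be the remaining coordinates, and put $\chi_r=\chi_1\cdots\chi_{r-1}$. Define
$$\phi=\rho\oplus\rho\eta\oplus\chi_1\oplus\dots\oplus\chi_r,$$
adding the trivial character if $N$ is even. This representation is multiplicity free and takes values in $SO_N$. We have

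(1) $\eta$ is not a product of determinants of constituents of $\phi$;

(2) if $\eta(\gamma)=-1$, then $\phi(\gamma)$ has both $1$ and $-1$ as eigenvalues.

For (1), all these determinants are trivial on the second factor. In (2), the eigenvalue $1$ is always present. The eigenvalue $-1$ occurs in $\rho(\gamma)\oplus-\rho(\gamma)$ unless $\rho(\gamma)$ is a rotation of order $4$, and then $\chi_1(\gamma)=-1$.

Pull the group back to $Spin_N$, and apply 2.1 to the resulting $2$-group. We obtain a lift $\tilde\phi$ of $\phi$. In the situation of (2), take unit eigenvectors for $1$ and $-1$. Their Clifford product conjugates $\tilde\phi(\gamma)$ to $-\tilde\phi(\gamma)$. Since the decomposition groups are cyclic, $\tilde\phi_v$ and $\tilde\phi_v\eta_v$ are conjugate for all $v$.

Each $\tilde\phi_v$ factors through a maximal torus, so it defines a unitary principal series of $G(F_v)$. Its generic constituent $\sigma_v$ satisfies $\sigma_v\otimes\eta_v\simeq\sigma_v$, where the twist is through the similitude factor.

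Let $\pi^1$ be the generic member of Arthur's packet for $\phi$ on $G^1$. It is cuspidal. Each $\pi^1_v$ occurs in the pull-back of $\sigma_v$, so $\pi^1$ has trivial central character. It therefore occurs in the pull-back of a cuspidal representation $\pi$ of $G(\mathbb A)$, by [HS, Chapter 4]. The representations $\pi_v$ and $\sigma_v$ share a constituent, so they are twists of one another. Hence $\pi\otimes\eta\simeq\pi$.

Xu [X, Proposition 1.7] proves that $m(\pi)$ is a multiple of the index of a certain subgroup $\alpha(\mathcal S_\phi)$ in the group of automorphic self-twists of $\pi$. This subgroup consists of products of determinants of constituents of $\phi$. By (1) it does not contain $\eta$. So $m(\pi)\ge2$.

### 2.4. Type $A$

Let $G=SL_n/\mu_d$ and $e=n/d$. The following extends Blasius's argument for $d=1$.

**Lemma.** *Suppose that $e$ has an odd prime factor, or that $e$ is even and $4$ divides $n$. Then multiplicity one fails for $G$.*

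*Proof.* Let $r$ be that prime in the first case, and let $r=4$ in the second. We first find a finite nilpotent group and an irreducible representation $\rho$ of it into $SL_r(\mathbb C)$ such that

(1) $\rho^\vee$ is not a twist of $\rho$, but on every cyclic subgroup it is a twist of $\rho$ by a character of order dividing $e$.

For odd $r$, take a faithful irreducible representation of the Heisenberg group of order $r^3$ and exponent $r$.

For $r=4$, take the preimage in $Spin_6=SL_4$ of the group $\Gamma_3$ of 2.2. Its centralizer is finite, so $\rho$ is irreducible. By 2.2(1), each element commutes up to sign with a unit vector of the Clifford algebra. Hence $\rho^\vee(\gamma)$ is conjugate to $\pm\rho(\gamma)$.

It remains to see that $\rho\otimes\rho$ contains no character. It is contained in $\phi\oplus\wedge^3\phi$, which is the sum of $\rho_1\otimes\rho_2\otimes\rho_3$ and of two-dimensional irreducible representations. The commutator $(1,1,-1)$ acts on $\rho_1\otimes\rho_2\otimes\rho_3$ by $-1$. This proves (1).

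Let $\rho'$ be an irreducible representation of a second finite nilpotent group into $SL_{n/r}(\mathbb C)$, for instance the one given by rescaled clock and shift matrices. Apply 2.1 to the product of the two groups. Let $\Pi$ and $\Pi'$ be the cuspidal representations of $PGL_n(\mathbb A)$ attached to $\rho\boxtimes\rho'$ and $\rho^\vee\boxtimes\rho'$. They are not twists of one another.

The image of $G(F_v)$ in $PGL_n(F_v)$ is defined by $\det\in F_v^{\times e}$. By (1), $\Pi$ and $\Pi'$ have isomorphic pull-backs to $G(\mathbb A)$. Let $\pi$ be the constituent that is generic for a fixed global Whittaker datum. Pull-back of functions preserves Whittaker coefficients, so it embeds both copies of $\pi$ in the cusp forms on $G$.

If $m(\pi)=1$, some $\varphi\in\Pi$ and $\varphi'\in\Pi'$ have the same non-zero pull-back. Then
$$a\mapsto\int_{G(F)\backslash G(\mathbb A)}\varphi(xa)\overline{\varphi'(xa)}\,dx$$
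defines, through the determinant, a non-zero continuous function on the compact group $\mathbb A^\times/F^\times\mathbb A^{\times e}$. A non-zero Fourier coefficient is a non-zero Petersson product between $\Pi'$ and a twist of $\Pi$. This is a contradiction. ∎

### 2.5. End of the proof

Let $G$ be split with multiplicity one. Theorem 1 excludes the exceptional types, $Spin_n$ for $n\ge7$, and the half-spin groups of rank at least $6$. The half-spin groups of rank $4$ are isomorphic to $SO_8$.

In types $B$, $C$ and $D$, the results of 2.2 and 2.3 then leave only $SO_{2n+1}$ and $Sp_{2n}$. In type $A$, the lemma of 2.4 leaves $e=1$, which gives $PGL_n$, and $e=2$ with $n=2m$ and $m$ odd. The latter gives $Sp_2$ when $m=1$ and $SL_{2m}/\mu_m$ when $m\ge3$. This proves Theorem 2.

## References

[A1] J. Arthur, *The invariant trace formula II. Global theory*, J. Amer. Math. Soc. 1 (1988).

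[A2] J. Arthur, *A local trace formula*, Publ. Math. IHÉS 73 (1991).

[A3] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).

[AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Stud. 120 (1989).

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.

[BDK] J. Bernstein, P. Deligne, D. Kazhdan, *Trace Paley–Wiener theorem for reductive p-adic groups*, J. Analyse Math. 47 (1986).

[Bl] D. Blasius, *On multiplicities for SL(n)*, Israel J. Math. 88 (1994).

[BM] C. Bonnafé, J. Michel, *Computational proof of the Mackey formula for q > 2*, J. Algebra 327 (2011).

[BP] R. Beuzart-Plessis, *A local trace formula for the Gan–Gross–Prasad conjecture for unitary groups: the archimedean case*, Astérisque 418 (2020).

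[Ca] R. Carter, *Finite groups of Lie type*, Wiley (1985).

[CG] G. Chenevier, W. T. Gan, *Spin(7) is unacceptable*, preprint (2023).

[CR] B. Chang, R. Ree, *The characters of $G_2(q)$*, Symposia Mathematica XIII (1974).

[DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[DM] F. Digne, J. Michel, *Representations of finite groups of Lie type*, first edition, Cambridge (1991).

[DW] D. DeGeorge, N. Wallach, *Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$*, Ann. of Math. 107 (1978).

[Ga] W. T. Gan, *Multiplicity formula for cubic unipotent Arthur packets*, Duke Math. J. 130 (2005).

[GGJ] W. T. Gan, N. Gurevich, D. Jiang, *Cubic unipotent Arthur parameters and multiplicities of square integrable automorphic forms*, Invent. Math. 149 (2002).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

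[HS] K. Hiraga, H. Saito, *On L-packets for inner forms of $SL_n$*, Mem. Amer. Math. Soc. 215 (2012).

[K1] R. Kottwitz, *Stable trace formula: elliptic singular terms*, Math. Ann. 275 (1986).

[K2] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[KV] D. Kazhdan, Y. Varshavsky, *On endoscopic transfer of Deligne–Lusztig functions*, Duke Math. J. 161 (2012); arXiv:0902.3426.

[La1] J.-P. Labesse, *Cohomologie, stabilisation et changement de base*, Astérisque 257 (1999).

[La2] J.-P. Labesse, *Stable twisted trace formula: elliptic terms*, J. Inst. Math. Jussieu 3 (2004).

[LL] J.-P. Labesse, R. Langlands, *L-indistinguishability for SL(2)*, Canad. J. Math. 31 (1979).

[Lp] E. Lapid, *Some results on multiplicities for SL(n)*, Israel J. Math. 112 (1999).

[Lr] M. Larsen, *On the conjugacy of element-conjugate homomorphisms*, Israel J. Math. 88 (1994).

[Lu] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. of Math. Stud. 107 (1984).

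[LW] B. Lemaire, J.-L. Waldspurger, *Données endoscopiques d'un groupe réductif connexe : applications d'une construction de Langlands*, arXiv (2019).

[MW] C. Mœglin, J.-L. Waldspurger, *Paquets stables de représentations tempérées et de réduction unipotente pour SO(2n+1)*, Invent. Math. 152 (2003).

[Ra] D. Ramakrishnan, *Modularity of the Rankin–Selberg L-series, and multiplicity one for SL(2)*, Ann. of Math. 152 (2000).

[Sh] J. Shalika, *The multiplicity one theorem for $GL_n$*, Ann. of Math. 100 (1974).

[So] J. Sonn, *Polynomials with roots in $\mathbb Q_p$ for all p*, Proc. Amer. Math. Soc. 136 (2008).

[Sp] N. Spaltenstein, *Caractères unipotents de ${}^3D_4(\mathbb F_q)$*, Comment. Math. Helv. 57 (1982).

[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[Ta] Y. Takanashi, *Endoscopic description of the local Langlands correspondence for $G_2$*, arXiv:2609.19439.

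[Wa] N. Wallach, *On the constant term of a square integrable automorphic form*, in Operator algebras and group representations II, Pitman (1984).

[Wg] S. Wang, *Dimension data, local and global conjugacy in reductive groups*, arXiv:0707.0144.

[X] B. Xu, *L-packets of quasisplit GSp(2n) and GO(2n)*, Math. Ann. 370 (2018); arXiv:1503.04897.
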